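\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\rk}{\operatorname{rk}}
\newtheorem{Lm}{Lemma}
\newtheorem{Th}{Theorem}
\newtheorem{Pp}{Proposition}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newcommand{\Sec}[1]{\bigskip\centerline{\scshape #1}\nopagebreak\medskip}
\newcommand{\Sub}[1]{\par\medskip\noindent #1}
\newcommand{\Step}[1]{\par\smallskip\noindent{\bf Step #1}.}

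\begin{document}
\title{Chowla's conjecture for quadratic and cubic polynomials in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $k$ be a finite field of characteristic two. Let $F$ be a nonconstant separable polynomial with coefficients in $k[T]$. Chowla's conjecture predicts that the M\"obius function has mean zero on the values of $F$. We prove this for every such $k$, including $\FF_2$, when $\deg F\le 3$. We also prove it for a class of polynomials of arbitrary degree, which contains the binomials $aX^d+b$ with $d$ odd. For quadratics and for general cubics we obtain a power saving. The proof expresses the Liouville function through Gauss sums of quadratic forms defined over Witt vectors of length two.
\end{abstract}

\Sec{1. Introduction}

\Sub{1.1} Chowla conjectured in \cite{Ch} that the Liouville function has mean zero on the values of any integer polynomial that is not a constant multiple of a square. A proof for products of two linear factors is given in the recent preprint \cite{OA}. We know of no irreducible polynomial of degree at least two over $\ZZ$ for which the conjecture has been proved.

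Let $k$ be a finite field with $q$ elements and of characteristic $p$. Let $F\in k[T][X]$ be separable over $k(T)$, of degree $d\ge 1$ in $X$. The function field form of the conjecture is
\begin{equation}\label{chowla}
\sum_{f\ \mathrm{monic},\ \deg f=n}\mu(F(f))=o(q^n),\qquad n\to\infty .
\end{equation}
Conrad, Conrad and Gross \cite{CCG} showed that separability cannot be dropped. The variant in which $n$ is fixed and $q\to\infty$ is treated in \cite{CR, Ca, En}. For fixed $q$, Sawin and Shusterman \cite{SS2} proved (\ref{chowla}) when $p$ is odd and $q>4\mathrm{e}^2d^2p^2$. This followed their paper \cite{SS1} on products of linear factors, where the question of characteristic two is raised. Another approach to parity problems at fixed $q$, through ratios of $L$-functions, is developed by Gou, Wang and Xu \cite{GWX}, who mention M\"obius cancellation on polynomial sequences as a possible extension.

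We prove (\ref{chowla}) for all even $q$ and all $F$ of degree at most three. We also prove it, in any degree, if the roots of $F$ satisfy a common linear differential equation of order one, possibly inhomogeneous. There is no lower bound on $q$. For example, (\ref{chowla}) holds over $\FF_2[T]$ for
$$
X^2+X+T,\qquad X^3+TX+1,\qquad X^d+T\quad (d\ \mbox{odd}),
$$
with a power saving in the first two cases. We do not prove the conjecture for a general polynomial of degree $d\ge 4$.

Our starting point is the idea on which Genestier and Lysenko \cite{GL}, following Gurevich and Hadani \cite{GH}, build the Weil representation in characteristic two. One lifts a symmetric bilinear form to the Witt vectors of length two. Its diagonal is then a quadratic form on the original space, and the Gauss sum of this form does the work of the missing quadratic character. We apply this to forms attached to a logarithmic differential $dZ/Z$ on a curve. The outcome is a formula for the Liouville function of the divisor of $Z$ as a product over the critical points and poles of $Z$.

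This formula factors $\mu(F(f+vt^2))$, as a function of $t$, into periodic pieces. If the periods are short, an elementary differencing argument gives cancellation in $t$ for any $q$. In general they are short only for a part of the pairs $(f,v)$. We construct a weight on such pairs using the Riemann hypothesis, and show that its average over $v$ is almost independent of $f$.

\Sub{1.2 {\scshape Notation}} From now on $q$ is even. Set $A=k[T]$ and $K=k(T)$. Write $A_n$ for the polynomials of degree $<n$, and $A_n^+$ for the monic ones of degree $n$. Set $|a|=q^{\deg a}$. The letter $P$ denotes a prime, that is, a monic irreducible polynomial, and $k_P=A/P$. The Liouville function is $\lambda(a)=\prod_P(-1)^{\ord_P a}$. The M\"obius function $\mu$ equals $\lambda$ on squarefree polynomials and is zero elsewhere. We set $\lambda(0)=\mu(0)=0$.

For a finite field $\kappa$ of characteristic two, $W_2(\kappa)$ is its ring of Witt vectors of length two. We write $\tr$ for both traces $\kappa\to\FF_2$ and $W_2(\kappa)\to\ZZ/4\ZZ$. The symbol $\EE$ denotes the mean over a finite set. Implied constants may depend on $q$ and $F$.

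\Sub{1.3 {\scshape Generalities on Gauss sums}} Let $V$ be a finite $\FF_2$-vector space. Let $Q:V\to\ZZ/4\ZZ$ satisfy $Q(x+y)-Q(x)-Q(y)=2B(x,y)$, where $B:V\times V\to\FF_2$ is bilinear and non-degenerate. Set
$$
\gamma(V,Q)=(\#V)^{-1/2}\sum_{x\in V}i^{Q(x)} .
$$
This is multiplicative in orthogonal sums. The following is standard (compare \cite{GL}, Sections 4.2 and 5.2).

\begin{Lm}\label{reduction}
One has $|\gamma(V,Q)|=1$. If $Q$ vanishes on a subspace $I$, then $Q$ descends to $I^\perp/I$ and $\gamma(V,Q)=\gamma(I^\perp/I,Q)$.
\end{Lm}
\begin{proof}
The squared modulus of the sum is $\sum_h i^{Q(h)}\sum_x(-1)^{B(x,h)}=\#V$. The sum over a coset $x+I$ equals $\#I\cdot i^{Q(x)}$ if $x\in I^\perp$, and is zero otherwise. Finally, $\#V=(\#I)^2\,\#(I^\perp/I)$.
\end{proof}

\Sub{1.4} Section 2 explains the motivation. The precise statements and the plan of the proof are in Section 3.

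\Sec{2. Pellet's formula and motivations}

\Sub{2.1} In odd characteristic, Pellet's formula expresses $\mu(f)$ through the quadratic character of the discriminant. So $\mu(f)$ is essentially the Jacobi symbol of $f$ modulo $f'$. Sawin and Shusterman exploit this by summing over polynomials with a fixed derivative. They also observe that $\mu$ restricts to a shifted Dirichlet character on every line in the $k[T^p]$-lattice $k[T]$. The use of such lines is taken from their work. They bound the resulting short sums by cohomological methods, and this is where $q$ has to be large.

In characteristic two every discriminant is a square. Swan \cite{Sw} recovers $\mu(f)$ by lifting $f$ to characteristic zero, and Berlekamp \cite{Be} by an additive invariant. Lifts to Witt vectors and residues are used in \cite{CCG} to compute $\mu(F(f))$ for inseparable $F$. Arf invariants of critical points appear in Takeuchi's work on epsilon factors \cite{Ta}. We need a formula that is local and holds on any curve.

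\Sub{2.2} Gauss sums with values in $\ZZ/4\ZZ$ detect parity because of the following classical identity of Hasse--Davenport type. Write $[x]=(x,0)\in W_2(\kappa)$, and set $\eta=-(1+i)/\sqrt2$.

\begin{Lm}\label{HD}
One has $(\#\kappa)^{-1/2}\sum_{x\in\kappa}i^{\tr [x]^2}=-\eta^{[\kappa:\FF_2]}$.
\end{Lm}
\begin{proof}
Since squaring permutes $\kappa$, we may replace $[x]^2$ by $[x]$. For a monic $h\in\FF_2[X]$ with roots $\alpha_j$ set $\chi(h)=i^{\sum_j[\alpha_j]}$. This function is completely multiplicative. The Witt coordinates of $\sum_j[\alpha_j]$ are the first two elementary symmetric functions of the roots. Hence $\sum_h\chi(h)z^{\deg h}=1+(1+i)z$. Taking the logarithmic derivative of the Euler product gives $\sum_{x\in\kappa}i^{\tr[x]}=-(-1-i)^{[\kappa:\FF_2]}$.
\end{proof}

In a product of such sums over several closed points, the powers of $\eta$ record only the total degree, while the signs count the points.

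\Sec{3. Main results}

\Sub{3.1 {\scshape Notation}} Fix $F\in A[X]$, separable over $K$ and of degree $d\ge1$. It need not be monic or irreducible. Let $L=K[X]/(F)$, and let $\theta\in L$ be the image of $X$. The derivation $d/dT$ extends uniquely to the \'etale algebra $L$. We denote it by $z\mapsto z'$.

\begin{Def}
The \emph{rank} of $F$ is $\rk F=\dim_K(K+K\theta+K\theta')$.
\end{Def}

Since $\theta'=(\partial F/\partial T)(\theta)/(\partial F/\partial X)(\theta)$, the rank is easy to compute. For $d\le2$ it equals $d$. For $X^3+TX+1$ one finds $\theta'=\theta^2$, so the rank is three.

\begin{Th}\label{main}
Let $q$ be any power of $2$, and let $\phi$ be either $\mu$ or $\lambda$.\\
1) There is an absolute constant $\delta>0$ such that, if $\rk F=d$, then
$$
\sum_{f\in A_n^+}\phi(F(f))\ll q^{(1-\delta)n}.
$$
2) If $\rk F\le 2$, then for $n\ge2$
$$
\sum_{f\in A_n^+}\phi(F(f))\ll q^n\,\frac{\log n}{n}.
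$$
\end{Th}

\begin{Cor}
For every even $q$, conjecture (\ref{chowla}) holds for\\
1) all separable $F$ of degree at most three;\\
2) all $aX^d+b$ with $d$ odd and $a,b\in A$ nonzero;\\
3) all separable $F$ with coefficients in $k[T^2]$.
\end{Cor}
\begin{proof}
If $d\le3$, then $\rk F=d$ or $\rk F\le2$. In case 2) one has $\theta'=\theta\,(ab)'/ab$. In case 3) one has $\theta'=0$.
\end{proof}

By 3), every separable $F$ satisfies the conjecture after the base change from $k[T]$ to $k[T^{1/2}]$.

\Sub{3.2} In Section 4 we prove the product formula for the Liouville function (Proposition~\ref{product}). It is an instance of Weil's reciprocity law for characters of the second degree \cite{W1}.

In Section 5 we attach to each line $t\mapsto f+vt^2$ an element $m\in L$, its modulus. We prove cancellation along the line when $m$ factors suitably (Proposition~\ref{line}). The method is the $q$-analog of van der Corput's differencing, due to Heath-Brown \cite{HB} and Graham--Ringrose \cite{GR}. The last step is a Gowers norm estimate in the spirit of \cite{FKM}.

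If $\rk F\le2$, there is a direction $v$ in which the modulus lies in $A$. Almost all lines in this direction are then suitable. This proves part 2) of Theorem~\ref{main} in Section 6.

If $\rk F=d$, the moduli fill a narrow sector in $L$. In Section 7 we count products of small primes in this sector (Proposition~\ref{equi}), much as one finds smooth numbers in short intervals under the Riemann hypothesis, cf.\ \cite{So}. In Section 8 we show that the corresponding lines cover the space of all $f$ evenly, and deduce part 1). The classical estimates we use are stated in Appendix A.

\Sub{3.3 {\scshape Comments on open problems}} Sections 4 and 5 apply to every separable $F$. But the moduli always lie in a subspace of $L$ of dimension $\rk F$. For $d\ge4$ and $\rk F=3$ we would therefore need many smooth values of a ternary form of degree $d$, which we are unable to produce. It would also be interesting to obtain a power saving when $\rk F=2<d$, and to treat small odd $q$.

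\Sec{4. The Liouville function as a product of Gauss sums}

\Sub{4.1} Let $\kappa$ be a finite field of characteristic two. Set $E=\kappa((u))$ and $\gp=u\kappa[[u]]$. Given $x\in E$ and $Z\in E^*$, lift them to $\tilde x,\tilde Z\in W_2(\kappa)((u))$ and set
$$
Q_Z(x)=\tr\Res\big(\tilde x^2\,d\tilde Z/\tilde Z\big)\in\ZZ/4\ZZ .
$$
This does not depend on the lifts. Indeed, $\tilde x^2$ depends only on $x$, and replacing $\tilde Z$ by $\tilde Z(1+2\tilde y)$ adds the exact form $d(2\tilde x^2\tilde y)$. In computations we lift zero coefficients to zero. One has $Q_{YZ}=Q_Y+Q_Z$ and
$$
Q_Z(x+y)-Q_Z(x)-Q_Z(y)=2B_Z(x,y),\qquad B_Z(x,y)=\tr\Res(xy\,dZ/Z).
$$

By Witt's explicit formula (\cite{Wi}, see also \cite{KW}), $Q_Z(x)$ is the local Artin--Schreier--Witt symbol of $(x,0)\in W_2(E)$ and $Z$. So it does not depend on $u$. Moreover, if $x$ and $Z\neq0$ lie in a global field of characteristic two, the reciprocity law says that the sum of $Q_Z(x)$ over all places is zero.

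\Sub{4.2} Assume $dZ\ne0$, and set $r=\ord(dZ/Z)+1\ge0$. Since $d\tilde Z/\tilde Z$ has at most a simple pole, $Q_Z$ vanishes on $\gp$. The orthogonal complement of $\gp$ for $B_Z$ is $\gp^{-r}$.

\begin{Def}
Pick a nonzero fractional ideal $I$ on which $Q_Z$ vanishes. Set
$$
\gamma(Z)=\gamma(I^\perp/I,Q_Z),\qquad
\epsilon(Z)=\gamma(Z)\,\big(-\eta^{[\kappa:\FF_2]}\big)^{-\ord Z}.
$$
\end{Def}

By Lemma~\ref{reduction} these numbers have modulus one and do not depend on $I$.

\begin{Lm}\label{local}
1) If $\ord Z\ge0$ and $\ord dZ=0$, then $\epsilon(Z)=1$.\\
2) If $\ord Y\ge 2\ord dZ-\ord Z+3$, then $\ord(Z+Y)=\ord Z$ and $\epsilon(Z+Y)=\epsilon(Z)$.\\
3) If $Z=a_0+a_2u^2+a_3u^3+\ldots$ with $a_0a_3\ne0$, then
$$
\epsilon(Z)=(-1)^{\tr(a_2^3/a_0a_3^2)}.
$$
\end{Lm}
\begin{proof}
1) Here $\ord Z$ is $0$ or $1$. In the first case $Q_Z$ vanishes on $\kappa[[u]]$, which is its own orthogonal complement. In the second case take $I=\gp$. The form on $I^\perp/I=\kappa$ is $x\mapsto\tr[x]^2$, and Lemma~\ref{HD} applies.

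2) The hypothesis says that $1+Y/Z\in1+\gp^{2r+1}$. The logarithmic differential of its lift has order at least $2r$. So $Z$ and $Z+Y$ have the same order and the same $r$, and their forms agree on $\gp^{-r}$.

3) The form attached to a constant is zero, so we may assume $a_0=1$. Take $I=\kappa[[u]]$, so that $I^\perp=\gp^{-2}$. One has
$$
d\tilde Z/\tilde Z=(2\tilde a_2u+3\tilde a_3u^2-2\tilde a_2^2u^3+\ldots)\,du .
$$
Hence, for $x,y\in\kappa$,
$$
Q_Z(xu^{-1}+yu^{-2})=2\tr(a_2x^2+a_3xy+a_2^2y^2).
$$
Since $\tr(a_2x^2)=\tr(a_2^{1/2}x)$, the sum over $x$ vanishes unless $y=a_2^{1/2}/a_3$. This gives the formula.
\end{proof}

\Sub{4.3} Let now $E$ be a global field of characteristic two. For a place $\gp$ write $\kappa_\gp$ for its residue field, and $\gamma_\gp,\epsilon_\gp$ for the above invariants of the completion.

\begin{Pp}\label{product}
For $Z\in E$ with $dZ\ne0$ one has
$$
\prod_\gp(-1)^{\ord_\gp Z}=\prod_\gp\epsilon_\gp(Z),
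$$
the products being over all places of $E$.
\end{Pp}
\begin{proof}
The divisor of $Z$ has degree zero, so the powers of $\eta$ cancel. It remains to prove $\prod_\gp\gamma_\gp(Z)=1$.

The sum of the local forms $B_Z$ makes the adele ring of $E$ self-dual, and $E^\perp=E$ (\cite{W2}, Chapter IV). Choose ideals $I_\gp$ as in the definition of $\gamma_\gp$, equal to the valuation ring for almost all $\gp$. Set $I=\prod_\gp I_\gp$. The finite space $V=I^\perp/I$ is the orthogonal sum of the local ones.

Let $J\subset V$ be the image of $E\cap I^\perp$. The quadratic form vanishes on $J$ by the reciprocity law. Since $(E\cap I^\perp)^\perp=E+I$, one has $J^\perp=J$. By Lemma~\ref{reduction} the Gauss sum of $V$ is $1$.
\end{proof}

\Sec{5. Cancellation along a line}

\Sub{5.1} Write $L=\prod_iL_i$ as a product of fields. Let $O=\prod_iO_i$ be the integral closure of $A$ in $L$. A place of $L$ is a place of one of the $L_i$. For a place $w$ over $\infty$, let $\deg_w$ be the multiple of $\ord_w$ that extends the degree on $K$.

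The element $T$ is not a square in any $L_i$. So each $z\in L$ is uniquely of the form
$$
z=z_0^2+Tz_1^2,\qquad z_0,z_1\in L,
$$
and $z'=z_1^2$. We use this notation for $\theta$, $f$ and $v$. The map $f\mapsto(f_0,f_1)$ is an additive bijection $A_{2N}\to A_N^2$. Set $[y,z]=y_0z_1+y_1z_0$. Then
\begin{equation}\label{mult}
yz=(y_0z_0+Ty_1z_1)^2+T[y,z]^2 .
\end{equation}

\begin{Lm}\label{rank}
One has $\rk F=\dim_K(K+K\theta_0+K\theta_1)$.
\end{Lm}
\begin{proof}
The span of $1,\theta,\theta'$ is that of $1,\theta_0^2,\theta_1^2$. So it suffices to see that elements $z^{(j)}\in L$ are dependent over $K$ if and only if their squares are. One direction follows by squaring a relation. Conversely, if $\sum_j(a_j^2+Tb_j^2)(z^{(j)})^2=0$, then uniqueness gives $\sum_j a_jz^{(j)}=\sum_j b_jz^{(j)}=0$.
\end{proof}

Fix a nonzero $c\in A$, divisible by the leading coefficient and the discriminant of $F$, with $c\theta_0,c\theta_1\in O$. At a prime $P\nmid c$ the algebra $O$ is unramified and is generated by $\theta$.

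\Sub{5.2} Let $N,R$ be integers with $R\le N/100$, and with $R$ sufficiently large in terms of $F$ and $q$. In particular $R>\deg c$. Let $v\in A$ be squarefree, which means that $v_0$ and $v_1$ are coprime. Set
$$
D=\max(\deg v_0,\deg v_1),\qquad M=N+D,\qquad H=N-D-3R,
$$
and assume $D\le N/2$.

\begin{Lm}\label{onto}
For any $j\ge D$ the additive map $f\mapsto[v,f]$ sends $A_{2j}$ onto $A_{j+D}$.
\end{Lm}
\begin{proof}
The image lies in $A_{j+D}$. The kernel consists of the $vt^2$ with $t\in A_{j-D}$. Now count elements.
\end{proof}

For $f\in A_{2N}$, the \emph{line} $(f,v)$ is the family $f+vt^2$, $t\in A_H$. Set
$$
\ell=[v,f]\in A_M,\qquad m=c\,(\ell+[v,\theta])\in O .
$$
Both are unchanged when $f$ is replaced by $f+vt^2$. We call $m$ the \emph{modulus} of the line. By (\ref{mult}) there is $s\in O$, independent of $t$, such that
\begin{equation}\label{Zt}
Z_t:=c^2v\,(f+vt^2+\theta)=(s+cvt)^2+Tm^2,\qquad dZ_t=m^2\,dT .
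\end{equation}

Suppose $\deg\ell\ge M-R$. Since $\deg_w[v,\theta]\le D+O(1)$, we get $\deg_wm=\deg(c\ell)$ for all $w\mid\infty$. In particular $m$ and the $Z_t$ lie in $L^*$. Let $\gn$ be the monic generator of $A\cap mO$. It divides the norm of $m$, and for $P\nmid c$ one has $\ord_P\gn=\max_{\gp\mid P}\ord_\gp m$. Write $\gn=\gn^\flat\gn^\sharp$, where $\gn^\flat$ collects the primes of degree $<R$ and $\gn^\sharp$ the others.

\begin{Def}
The line $(f,v)$ is \emph{good} if
\begin{itemize}
\item[(G1)] $\deg\ell\ge M-R$;
\item[(G2)] $\deg\gn^\flat\le H/5$;
\item[(G3)] $\gn^\sharp$ is squarefree and prime to $v$;
\item[(G4)] all prime factors of $\gn^\sharp$ have degree $\le H-R$, and at least one has degree $\le H/2$.
\end{itemize}
\end{Def}

\begin{Pp}\label{line}
There is $\beta\in(0,1/2]$, depending only on $d$, such that for every good line
$$
\EE_{t\in A_H}\,\phi(F(f+vt^2))\ll Nq^{-\beta R}.
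$$
\end{Pp}

The proof is given in Sections 5.3 and 5.4.

\Sub{5.3 {\scshape Factorization on a good line}}

\begin{Lm}\label{factor}
Let $(f,v)$ be good. For $t\in A_H$ outside a subset of density $O(Nq^{-R})$ one has
$$
\phi(F(f+vt^2))=b(t)\prod_{P\mid\gn^\sharp}\sigma_P(t),
$$
where the functions $b$ and $\sigma_P$ on $A_H$ are as follows.\\
1) One has $|b|\le1$, and $b$ is invariant under the subgroup $c^a(\gn^\flat)^4A_R\subset A_H$. Here the integer $a$ depends only on $F$ and $q$.\\
2) Let $x,y\in k_P$ be the images of $cvt$ and $(cvt)'$. Then $\sigma_P(t)=(-1)^{\tr g_P(x,y)}$, where
$$
g_P(x,y)=\sum_{j=1}^{d_P}\frac{a_j(y+b_j)^3}{x+s_j},\qquad 1\le d_P\le d .
$$
The triples $(a_j,b_j,s_j)\in\bar k_P^3$ form a Galois-stable set, the $a_j$ are nonzero, and the $s_j$ are distinct. A term with $x=s_j$ is read as zero.
\end{Lm}
\begin{proof}
\Step1 Let $P\nmid c$ and $h\in A$. At most one $\gp\mid P$ contains $h+\theta$, and it has residue field $k_P$. So $\ord_PF(h)=\sum_{\gp\mid P}\ord_\gp(h+\theta)$. For $P\mid c$, the number $\ord_PF(h)$ is a constant plus a fixed integral combination of the $\ord_\gp(h+\theta)$ with $\gp\mid P$.

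The factor $c^2v$ in (\ref{Zt}) does not depend on $t$. Applying Proposition~\ref{product} to each $L_i$, we get
\begin{equation}\label{lam}
\lambda(F(f+vt^2))=\pm\prod_{\gp\mid c\infty}(\pm1)^{\ord_\gp Z_t}\prod_{\gp\mid cm\infty}\epsilon_\gp(Z_t),
\end{equation}
with signs independent of $t$. The remaining places drop out by Lemma~\ref{local}, 1).

If $P\nmid c$ and $P^2\mid F(f+vt^2)$, then $\ord_\gp Z_t\ge2$ for some $\gp\mid P$. By (\ref{Zt}) this $\gp$ divides both $m$ and $s+cvt$. So to pass from $\lambda$ to $\mu$ we multiply (\ref{lam}) by the indicator functions of the conditions $P^2\nmid F(f+vt^2)$ for $P\mid c\gn$. Each of these depends only on $t$ modulo $P$.

\Step2 Let $b$ be the product of the initial sign and all the factors over $c\,\gn^\flat\infty$. We apply Lemma~\ref{local}, 2).

At $w\mid\infty$ take the function (\ref{Zt}) at $t=0$ for $Z$, and $Y=(cvt)^2$. The hypothesis of that lemma reads $\deg Y\le4\deg_wm-\deg_wZ-O(1)$. By (G1) the right side is at least $2M-4R-O(1)$. The left side is at most $4D+2H+O(1)=2M-6R+O(1)$. As $R$ is large, the factors at $w$ are constant on $A_H$.

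At a finite place one has $\ord_\gp Z_t\ge0$. So $\ord_\gp Z_t$ and $\epsilon_\gp(Z_t)$ are unchanged by $t\mapsto t+h$ as soon as
$$
2\ord_\gp h\ge4\ord_\gp m+2\ord_\gp dT+3 .
$$
For $\gp\mid c\gn^\flat$ one has $\ord_\gp\gn^\flat\ge\ord_\gp m$, and $\ord_\gp dT=0$ unless $\gp\mid c$. Thus the inequality holds for $h\in c^a(\gn^\flat)^4A$ with a suitable $a$. The inclusion $c^a(\gn^\flat)^4A_R\subset A_H$ follows from (G2). This proves 1).

\Step3 Let $P\mid\gn^\sharp$, and let $\gp\mid P$ divide $m$. By (G3), $\ord_\gp m=1$ and $P\nmid cv$. Discard the $t$ with $\gp\mid s+cvt$. They lie in at most one class modulo $P$, and $R\le\deg P\le H$. There are $O(N)$ such places $\gp$, so the discarded set has density $O(Nq^{-R})$. For the remaining $t$ the indicator function at $P$ equals $1$, by Step 1.

Let $\alpha\in\kappa_\gp$ be the residue of $T$, and expand $Z_t$ in the uniformizer $u=T-\alpha$. With bars denoting residues,
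$$
Z_t=(x+\bar s)^2+\big((y+\overline{s'})^2+\alpha\,\overline{m'}^{\,2}\big)u^2+\overline{m'}^{\,2}u^3+\ldots,\qquad \overline{m'}\ne0 .
$$
The trace is invariant under taking square roots. So Lemma~\ref{local}, 3) shows that $\epsilon_\gp(Z_t)$ is $-1$ to the power
$$
\tr\frac{(y+\overline{s'}+\alpha^{1/2}\,\overline{m'})^3}{\overline{m'}^{\,2}\,(x+\bar s)} .
$$
Summing this fraction over these $\gp$ and over the $k_P$-embeddings $\kappa_\gp\to\bar k_P$ gives $g_P$. Distinct pairs of a place and an embedding send $\theta$ to distinct roots of $F$ modulo $P$. Since $s^2\equiv c^2v(f+\theta)$ modulo $\gp$, they also send $s$ to distinct elements $s_j$.
\end{proof}

\Sub{5.4 {\scshape Differencing}} For a real function $\Psi$ on an abelian group set $\Delta_h\Psi(t)=\Psi(t)\Psi(t+h)$.

\begin{Lm}\label{vdC}
Let $G_1,\ldots,G_r$ be subgroups of a finite abelian group $G$. Let $\Psi:G\to\{\pm1\}$, and let $b:G\to\CC$ be $G_1$-invariant with $|b|\le1$. Then
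$$
|\EE_G\,b\Psi|^{2^r}\le\EE_{h_1\in G_1,\ldots,h_r\in G_r}\,\EE_G\,\Delta_{h_1}\cdots\Delta_{h_r}\Psi .
$$
\end{Lm}
\begin{proof}
By invariance and the Cauchy--Schwarz inequality,
$$
|\EE_G\,b\Psi|^2\le\EE_{t\in G}\,|\EE_{h\in G_1}\Psi(t+h)|^2=\EE_{h\in G_1}\EE_G\,\Delta_h\Psi .
$$
Iterate with $b=1$, using the convexity of the square.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{line}]
Pick $P\mid\gn^\sharp$ of degree $\le H/2$. Write $\gn^\sharp/P$ as a product of as few polynomials $B_1,\ldots,B_J$ of degree $\le H-R$ as possible. This can be done by (G4). Any two of them have total degree $>H-R\ge0.46N$, while $\deg\gn\le 1.5\,dN+O(1)$. So $J\le8d$.

Apply Lemma~\ref{vdC} to $G=A_H$, to $\Psi=\prod_{P^*\mid\gn^\sharp}\sigma_{P^*}$, and to $r=3J+1$ subgroups. The first is $c^a(\gn^\flat)^4A_R$. The others are the $B_jA_R$, each taken three times.

Let $P^*\mid B_j$. A shift of $t$ by an element of $B_jA_R$ fixes the coordinate $x\in k_{P^*}$ and translates $y$. For fixed $x$, the function $g_{P^*}(x,y)$ is a polynomial of degree at most three in $y$. The maps $y$ and $y^2$ are additive, and $y^3$ is their product. So all third differences of this polynomial vanish. It follows that
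$$
\Delta_{h_1}\cdots\Delta_{h_r}\Psi=\Delta_{h_1}\cdots\Delta_{h_r}\sigma_P .
$$

Since $P\nmid cv$, the map $t\mapsto(x,y)$ is an additive bijection $A/P^2\to k_P^2$. Since $2\deg P\le H$, the mean over $t\in A_H$ is a mean over $(x,y)\in k_P^2$. For $S\subset\{1,\ldots,r\}$ let $(x_S,y_S)$ be the image of $\sum_{j\in S}h_j$. We must bound the mean of $(-1)^{\tr g(x,y)}$, where
$$
g(x,y)=\sum_Sg_P(x+x_S,\,y+y_S).
$$
Each of our subgroups has $q^R$ elements and injects into $k_P$. So for all but a proportion $O(q^{-R})$ of the tuples $(h_1,\ldots,h_r)$, one has $x_S\ne s_1+s_j$ for all $j$ and all $S\ne\emptyset$.

Fix such a tuple and $y\ne b_1$. As a rational function of $x$ over $k_P$, the function $g$ has at most $2^rd$ poles, all simple. It does have a pole at $s_1$, because only one term contributes to it. By A.1 the mean over $x$ is $O(|P|^{-1/2})$. The $O(1)$ values of $x$ at which a denominator vanishes, and the value $y=b_1$, contribute $O(|P|^{-1})$.

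Thus the right side in Lemma~\ref{vdC} is $O(q^{-R/2})$. Together with Lemma~\ref{factor} this proves the proposition with $\beta=2^{-24d-2}$.
\end{proof}

\Sub{5.5} Given a large $n$, choose $N$ with $n<2N\le n+2$. Define $\Phi$ on $A_{2N}$ by $\Phi(f)=\phi(F(f))$ for $f\in A_n^+$, and $\Phi(f)=0$ otherwise. Theorem~\ref{main} is a bound for the mean of $\Phi$. For $t\in A_H$ one has $\deg(vt^2)<n$. So a line is either contained in $A_n^+$ or disjoint from it, and Proposition~\ref{line} bounds the mean of $\Phi$ on every good line.

\Sec{6. Polynomials of rank at most two}

\Sub{6.1} Assume $\rk F\le2$. By Lemma~\ref{rank} there are coprime $v_0,v_1\in A$ with $v_0\theta_1+v_1\theta_0\in K$. Fix $v=v_0^2+Tv_1^2$, so that $D=O(1)$. Then $m=c\ell+h$ for a fixed $h\in A$, and $\gn$ is a constant multiple of $m$. Take $R=\lceil2\beta^{-1}\log_qN\rceil$.

\begin{Lm}\label{most}
The line $(f,v)$ is good for all but a proportion $O(R/N)$ of $f\in A_{2N}$.
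\end{Lm}
\begin{proof}
By Lemma~\ref{onto}, $\ell$ is uniformly distributed in $A_M$. So (G1) fails with probability $q^{-R}$. The map $\ell\mapsto m$ injects $A_M$ into $A_{M'}$ for some $M'=N+O(1)$. Hence it suffices to bound the proportion of nonzero $m\in A_{M'}$ that violate one of the other conditions. We use that there are at most $q^j/j$ primes of degree $j$.

The mean of $\deg\gn^\flat$ is at most $\sum_{\deg P<R}\deg P/(|P|-1)\ll R$. So (G2) fails with probability $O(R/N)$.

For large $N$ one has $R>\deg v$. So (G3) fails with probability at most $\sum_{\deg P\ge R}|P|^{-2}\ll q^{-R}$.

A prime factor of degree $>H-R$ occurs with probability at most $\sum_{H-R<j<M'}1/j\ll R/N$.

Suppose finally that (G1) and (G2) hold, and that all prime factors of $\gn^\sharp$ have degree $>H/2$. Then $\gn^\sharp$ is a product of one or two such primes. For a given $\gn^\flat$ the number of these $m$ is
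$$
\ll\frac{q^{M'}}{N|\gn^\flat|}\Big(1+\sum_{H/2<\deg P<M'}|P|^{-1}\Big)\ll\frac{q^{M'}}{N|\gn^\flat|}.
$$
The sum of $|\gn^\flat|^{-1}$ is at most $\prod_{\deg P<R}(1-|P|^{-1})^{-1}\ll R$.
\end{proof}

\Sub{6.2} By Lemma~\ref{most} and Proposition~\ref{line},
$$
\EE_f\,\Phi(f)=\EE_f\,\EE_{t\in A_H}\Phi(f+vt^2)\ll\frac RN+Nq^{-\beta R}\ll\frac{\log N}{N}.
$$
Part 2) of Theorem~\ref{main} is proved.

\Sec{7. A weight on the smooth moduli}

\Sub{7.1} In Sections 7 and 8 we assume $\rk F=d$. So $d\le3$, and $1,\theta_0,\theta_1$ span $L$ by Lemma~\ref{rank}. Let $\delta_0>0$ be a sufficiently small absolute constant, and let $N$ be large. Set
$$
D=\lfloor N/2\rfloor,\qquad R=\lfloor\delta_0N\rfloor,\qquad\rho=6R,
$$
and define $M,H$ as in 5.2. Let $e$ be the largest multiple of $6$ not exceeding $N/100$. It is divisible by the degree over $k$ of the constant field of each $L_i$. Since $N$ is large, the constants in the terms $O(\rho)$ below may be taken absolute.

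Degrees of ideals are taken over $k$. Let $\pi_i$ be the number of prime ideals of $O_i$ of degree $e$. For an ideal $\gb\subset O_i$ of degree at least $2e$, define $j\ge1$ by $e\le\deg\gb-je<2e$, and set
$$
\nu_i(\gb)=(q^e/\pi_i)^j\;\#\{(\ga,\gp_1,\ldots,\gp_j)\mid\gb=\ga\gp_1\cdots\gp_j\}.
$$
Here $\ga$ is an integral ideal and the $\gp_1,\ldots,\gp_j$ are primes of degree $e$. The unrestricted factor $\ga$ serves to make the weight unbiased at small primes.

\begin{Def}
For $(\ell,v)\in A_M\times A_{2D}^+$ let $m=c(\ell+[v,\theta])$. Set
$$
\nu(\ell,v)=\prod_i\nu_i(mO_i)\quad\mbox{if }\deg\ell\ge M-R,
$$
and $\nu(\ell,v)=1$ otherwise.
\end{Def}

In the first case $\deg mO_i=[L_i:K]\deg(c\ell)$. So $j$ is bounded, and so is the number of factorizations. Since $\pi_i\gg q^e/e$ by A.2, one has $0\le\nu\ll N^{O(1)}$.

\begin{Pp}\label{equi}
Let $G\in A$ be nonzero of degree $\le2\rho$. Set
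$$
\Gamma_G=\{(\ell,v)\in GA\times G^2A\mid\deg\ell<M-\rho,\ \deg v<2D-2\rho\}.
$$
The mean of $\nu$ over any coset of $\Gamma_G$ in $A_M\times A_{2D}^+$ is $1+O(q^{-N/10})$.
\end{Pp}

\Sub{7.2} We prove the proposition by splitting the coset into ray classes.

\begin{proof}
Let $X$ be the coset. The condition $\deg\ell\ge M-R$ holds everywhere or nowhere on $X$, and we may assume that it holds. The map $(\ell,v)\mapsto m$ is additive, so its nonempty fibres on $X$ have equal size. Thus we must find the mean of $\nu(z):=\prod_i\nu_i(zO_i)$ over the image $m(X)$.

\Step1 Set $A_\infty=k[[T^{-1}]]$. Let $O_\infty$ be the product of the valuation rings of the completions of $L$ over $\infty$. Then $\cO=A_\infty+T^{-N}O_\infty$ is a ring, and $U=1+T^{-2\rho}\cO$ is an open subgroup of $O_\infty^*$.

Choose a basis of $L$ among $1,\theta_0,\theta_1$, starting with $1$. Fix a nonzero $c^*\in A$ such that the elements of $c^*c^{-1}O$ have coordinates in $A$. Set $G^*=c^*G$. For $y\in O\cap L^*$ define its \emph{cell} to be
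$$
\{z\in O\mid z\equiv y\bmod G^*O,\ \ z\in yU\}.
$$
The cells form a partition of $O\cap L^*$.

We claim that $m(X)$ is a union of cells. Any $y\in m(X)$ lies in $T^{M+O(1)}\cO$. For $z$ in its cell, $(z-y)/c$ therefore lies in $T^{M-2\rho+O(1)}\cO$. Its coordinates lie in $GA$. The first has degree $\le M-2\rho+O(1)$, and the others have degree $\le D-2\rho+O(1)$. So $z-y\in m(\Gamma_G)$, which proves the claim. It now suffices to treat the cell of one $y\in m(X)$.

\Step2 Set $\gd=yO+G^*O$ and $\gq=G^*\gd^{-1}$. Let $C$ be the quotient of the idele group of $L$ by $L^*\cU$, where
$$
\cU=U\times\prod_{\gp\mid\gq}(1+\gq O_\gp)\times\prod_{\gp\nmid\gq\infty}O_\gp^* .
$$
An ideal prime to $\gq$ has a class in $C$. The congruence $z\equiv y \bmod G^*O$ says that $z\in\gd$ and that $z/y\in1+\gq O_\gp$ for $\gp\mid\gq$. Hence $z\mapsto z\gd^{-1}$ maps the cell onto the set of integral ideals prime to $\gq$ in the class of $y\gd^{-1}$. It is injective, because a unit of $O$ lying in $U$ is constant in each component, and so equals $1$.

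Let $C^0\subset C$ be the finite subgroup of classes of degree zero in each component. Extend each character $\chi$ of $C^0$ to a unitary character of $C$, and let $\chi_i$ be its restriction to the ideles of $L_i$. By orthogonality, the sum of $\nu$ over the cell is
\begin{equation}\label{orth}
\frac1{\#C^0}\sum_\chi\bar\chi(y\gd^{-1})\prod_iS_i(\chi),\qquad S_i(\chi)=\sum_\gb\nu_i(\gd\gb)\chi_i(\gb).
\end{equation}
Here $\gb$ runs over the ideals of $O_i$ prime to $\gq$ of the same degree as $y\gd^{-1}O_i$. Let $n_i$ be their number.

\Step3 For $\delta_0$ small one has $\deg G^*O_i\le e/2$. So no prime of degree $e$ divides $\gd\gq$. With $j$ attached to $yO_i$ as in 7.1, we get
$$
S_i(\chi)=\Big(\frac{q^e}{\pi_i}\sum_{\deg\gp=e}\chi_i(\gp)\Big)^j\sum_\ga\chi_i(\ga).
$$
Here $\ga$ runs over the ideals prime to $\gq$ of degree $\deg(y\gd^{-1}O_i)-je$. This degree is at least $e/2+\deg\gq O_i$. By A.2 there are exactly $q^{-je}n_i$ such ideals.

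Call $\chi_i$ \emph{principal} if it is trivial on the ideles of degree zero. In this case it depends only on the degree, and $S_i(\chi)=\chi_i(y\gd^{-1}O_i)\,n_i$.

Suppose that $\chi_i$ is not principal. Since $U\supset1+T^{-N-2\rho}O_\infty$, it has a modulus of degree $[L_i:K]N+O(\rho)$. By A.3 and the trivial bound for the sum over $\ga$,
\begin{equation}\label{Si}
S_i(\chi)\ll N^{O(1)}q^{-je/2}\,n_i\ll N^{O(1)}q^{-[L_i:K]M/2+e+O(\rho)}\,n_i .
\end{equation}
Moreover $\sum_\gb\chi_i(\gb)=0$ by A.3, because the degree of $\gb$ is $[L_i:K]M+O(\rho)$. Using (\ref{orth}) with $1$ in place of $\nu$, we see that the cell has exactly $\prod_in_i/\#C^0$ elements. This is also the contribution of the trivial character to (\ref{orth}).

\Step4 For a nontrivial $\chi$ let $J\ne\emptyset$ be the set of $i$ for which $\chi_i$ is not principal. Set $d_J=\sum_{i\in J}[L_i:K]$. Use a subscript $J$ for the projection to these components. The number of $\chi$ with a given $J$ is at most a product of class numbers times the index of $\cU_J$ in the unit ideles.

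The finite places contribute $q^{O(\rho)}$ to this index. Comparing additive measures, the infinite places contribute at most
$$
[O_{\infty,J}:T^{-2\rho}\cO_J]=q^{(d_J-1)N+2\rho d_J}.
$$
By (\ref{Si}), these characters change the mean of $\nu$ over the cell by
$$
\ll N^{O(1)}q^{(d_J-1)N-d_JM/2+3e+O(\rho)} .
$$
As $M=3N/2+O(1)$ and $d_J\le3$, the exponent is at most $-N/4+3N/100+O(\rho)$. This is less than $-N/5$ for $\delta_0$ small.
\end{proof}

\Sec{8. Averaging over the directions}

\Sub{8.1} For $f\in A_{2N}$ and $v\in A_{2D}^+$ set
$$
\omega_v(f)=\mu(v)^2\,\nu([v,f],v),\qquad W(f)=\EE_{v\in A_{2D}^+}\,\omega_v(f).
$$
The function $\omega_v$ is constant on the lines in the direction $v$. We show that $\Phi$ is almost orthogonal to $W$, and then that $W$ is almost constant.

\begin{Lm}\label{corr}
One has $\EE_f\,\Phi(f)W(f)\ll N^{O(1)}q^{-\beta R}$.
\end{Lm}
\begin{proof}
The left side equals $\EE_{f,v}\,\omega_v(f)\,\EE_{t\in A_H}\Phi(f+vt^2)$. By Proposition~\ref{line}, it suffices to show that the pairs $(f,v)$ with $\omega_v(f)\ne0$ that are not good have density $O(q^{-R})$.

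For each squarefree $v$, the element $\ell$ is uniformly distributed in $A_M$. So (G1) fails with probability $q^{-R}$. Suppose that (G1) holds and $\omega_v(f)\ne0$. Then each $mO_i$ is the product of an ideal of degree $<2e$ and of one or more primes of degree $e$. The latter lie over primes of $A$ of degree between $e/3$ and $e$, and $e/3\ge R$. Hence $\deg\gn^\flat<6e\le H/5$, one has $\gn^\sharp\ne1$, and all prime factors of $\gn$ have degree $<2e$. So (G2) and (G4) hold.

If (G3) fails, there is $P$ with $R\le\deg P<2e$ such that $P^2\mid\gn$, or $P$ divides both $\gn$ and $v$. For fixed $v$ and $\gp\mid P$, the condition $\gp^j\mid m$ confines $\ell$ to at most one class modulo $P^j$. Also $P\mid v$ has probability $|P|^{-1}$. So both events have probability at most $d\,|P|^{-2}$. The sum over $P$ is $O(q^{-R})$.
\end{proof}

\Sub{8.2} Set $W^0=W-(1-q^{-1})$.

\begin{Lm}\label{cosets}
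Let $G\in A$ be nonzero of degree $\le\rho$. The mean of $W^0$ over any coset $f+G^2A_{2N-2\rho}$ in $A_{2N}$ is $O(N^{O(1)}q^{-\rho})$.
\end{Lm}
\begin{proof}
For squarefree $v$, Lemma~\ref{onto} shows that $[v,\cdot]$ maps the coset onto $[v,f]+GA_{M-\rho}$, with fibres of equal size. Write $\mu(v)^2=\sum_{a^2\mid v}\mu(a)$, with $a$ monic. The mean of $W$ over the coset becomes
$$
\sum_{\deg a\le D}\frac{\mu(a)}{|a|^2}\;\EE_{X_a}\,\nu,\qquad
X_a=\{(\ell,v)\mid v\in A_{2D}^+,\ a^2\mid v,\ \ell\in[v,f]+GA_{M-\rho}\}.
$$
The terms with $\deg a>\rho$ contribute $O(N^{O(1)}q^{-\rho})$.

Let $\deg a\le\rho$. For $(\ell,v)\in\Gamma_{aG}$ the polynomial $\ell+[v,f]$ is divisible by $G$ and has degree $<M-\rho$. So $X_a$ is a union of cosets of $\Gamma_{aG}$, and $\EE_{X_a}\nu=1+O(q^{-N/10})$ by Proposition~\ref{equi}. Finally, $\sum_{\deg a\le\rho}\mu(a)|a|^{-2}=1-q^{-1}$.
\end{proof}

\Sub{8.3} Identify $A_{2N}$ with the $k$-vector space $A_N^2$ by $f\mapsto(f_0,f_1)$. Its characters are $(-1)^{\tr\xi}$, where $\xi$ runs over the $k$-linear forms. Under this identification the set of $vt^2$ with $t\in A_H$ becomes the subspace $(v_0,v_1)A_H$. Let $\tau(\xi)$ be the proportion of $v\in A_{2D}^+$ such that $\xi$ vanishes on this subspace. The next lemma is a form of the familiar fact that a Hankel matrix of small rank comes from a short linear recurrence.

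\begin{Lm}\label{hankel}
If $\tau(\xi)>q^{-R}$, then $\xi$ vanishes on $G\cdot A_{N-5R}^2$ for some nonzero $G\in A_R$. There are at most $q^{11R}$ such $\xi$.
\end{Lm}
\begin{proof}
Consider the pairing $A_D^2\times A_H\to k$ sending $((x,y),t)$ to $\xi(xt,yt)$. As $v$ runs over $A_{2D}^+$, the pair $(v_0,v_1)$ runs over a coset of $A_D^2$. The pairs counted by $\tau(\xi)$ form a coset of the left kernel. So the pairing has rank $<R$.

The right kernel therefore contains a nonzero $G\in A_R$. Likewise, the left kernel contains $(x,0)$ for some nonzero $x\in T^{D-R}A_R$. Hence $\xi$ vanishes on $G(A_D+xA_{H-R})\times0$. By Euclidean division by $x$, the space $A_D+xA_{H-R}$ contains $A_{D+H-2R}=A_{N-5R}$. The same argument applies to the second coordinate, with the same $G$.

There are fewer than $q^R$ choices of $G$, and $G\cdot A_{N-5R}^2$ has codimension $10R$.
\end{proof}

\begin{Pp}\label{flat}
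One has $\EE_f\,|W^0(f)|^2\ll N^{O(1)}q^{-R}$.
\end{Pp}
\begin{proof}
Normalize Fourier coefficients as means. By Parseval's identity we must bound $\sum_\xi|\widehat{W^0}(\xi)|^2$.

Suppose $\tau(\xi)\le q^{-R}$, so that $\xi\ne0$. The coefficient $\hat\omega_v(\xi)$ is zero unless $\xi$ vanishes on $(v_0,v_1)A_H$. By the Cauchy--Schwarz inequality,
$$
|\widehat{W^0}(\xi)|^2=|\EE_v\,\hat\omega_v(\xi)|^2\le\tau(\xi)\,\EE_v\,|\hat\omega_v(\xi)|^2 .
$$
So these $\xi$ contribute at most $q^{-R}\,\EE_{v,f}\,\omega_v(f)^2\ll N^{O(1)}q^{-R}$.

Suppose $\tau(\xi)>q^{-R}$. By Lemma~\ref{hankel}, $\xi$ is constant on the cosets of $G^2A_{2N-2\rho}$ in $A_{2N}$, for some nonzero $G\in A_R$. By Lemma~\ref{cosets}, $\widehat{W^0}(\xi)\ll N^{O(1)}q^{-\rho}$. So these $\xi$ contribute $O(N^{O(1)}q^{11R-2\rho})$, and $11R-2\rho=-R$.
\end{proof}

\Sub{8.4} By Lemma~\ref{corr}, Proposition~\ref{flat} and the Cauchy--Schwarz inequality,
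$$
(1-q^{-1})\,\EE_f\,\Phi=\EE_f\,\Phi W-\EE_f\,\Phi W^0\ll N^{O(1)}\big(q^{-\beta R}+q^{-R/2}\big).
$$
Here $R=\delta_0n/2+O(1)$. Since $d\le3$, the constant $\beta$ is bounded below by an absolute positive constant. This proves part 1), and the proof of Theorem~\ref{main} is complete.

\Sec{Appendix A. Generalities on $L$-functions}

\Sub{A.1} Let $\kappa$ be a finite field of characteristic two. Let $g\in\kappa(X)$ have exactly $B\ge1$ poles on the projective line over $\bar\kappa$, all of them simple. Weil's bound (see \cite{MM}) gives
$$
\Big|\sum_x(-1)^{\tr g(x)}\Big|\le2B\,(\#\kappa)^{1/2},
$$
where $x$ runs over the elements of $\kappa$ that are not poles.

\Sub{A.2} Let $E$ be a finite separable field extension of $K$, and let $O_E$ be the integral closure of $A$ in it. Let $h$ be the degree over $k$ of its constant field. In A.2 and A.3 the constants depend only on $E$.

If $e$ is large and divisible by $h$, then $O_E$ has $\asymp q^e/e$ prime ideals of degree $e$ (\cite{Ro}, Chapter 5).

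There is $C_E>0$ with the following property. Let $\gq$ be a nonzero ideal. If $h\mid b$ and $b-\deg\gq$ exceeds a suitable constant, then the number of ideals of degree $b$ prime to $\gq$ is exactly
$$
C_E\,q^b\prod_{\gp\mid\gq}(1-q^{-\deg\gp}).
$$
Indeed, the zeta function of $E$ with the Euler factors over $\gq\infty$ removed is a polynomial in $z^h$, of degree at most $\deg\gq+O(1)$ in $z$, divided by $1-(qz)^h$.

\Sub{A.3} Let $\gm$ be an effective divisor of $E$ whose support contains the places over $\infty$. Let $\chi$ be a unitary idele class character with modulus $\gm$, nontrivial on the classes of degree zero. Then $\sum_\gb\chi(\gb)z^{\deg\gb}$, summed over the ideals of $O_E$ prime to $\gm$, is a polynomial of degree at most $\deg\gm+O(1)$. By the Riemann hypothesis, proved by Weil, its inverse roots have modulus at most $q^{1/2}$. Consequently
$$
\sum_{\deg\gp=e,\ \gp\nmid\gm}\chi(\gp)\ll(\deg\gm)\,q^{e/2}.
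$$
See \cite{W2}, Chapter VII and \cite{Ro}, Chapter 9.

\end{document}
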